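\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\AI}{\mathrm{AI}}
\newcommand{\As}{\mathrm{As}}
\newcommand{\Gal}{\mathrm{Gal}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Res}{Res}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}

\begin{document}

\title[Critical values of exterior, symmetric and tensor powers]
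{Eisenstein cohomology and critical values of exterior power, symmetric power
and tensor product $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove an algebraicity theorem for the critical values, to the right of the
centre, of exterior power and symmetric power $L$-functions of any degree on
$\GL_n$, and of tensor products of any number of these. The cuspidal
representations are conjugate self-dual over a CM field, with algebraic infinity
types in general position. Up to $\Qb^\times$, each value is the monomial
predicted by Deligne's conjecture in the periods of the standard $L$-functions.
In particular, Deligne's conjecture for the standard $L$-functions implies it,
up to $\Qb^\times$, for all the others. No functorial lift is assumed to exist.

\smallskip\noindent
R\'esum\'e: Nous d\'emontrons un th\'eor\`eme d'alg\'ebricit\'e pour les valeurs
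critiques, \`a droite du centre, des fonctions $L$ de puissances ext\'erieures et
sym\'etriques de $\GL_n$ et de leurs produits tensoriels, pour les
repr\'esentations cuspidales conjugu\'ees autoduales sur un corps CM dont le type
\`a l'infini est en position g\'en\'erale.
\end{abstract}

\maketitle

\section{The general setting}\label{sec:general}

Let $F$ be an imaginary CM field, $F^+$ its maximal totally real subfield,
$d=[F^+:\Q]$, and $c$ the complex conjugation. We fix a CM type $\Phi$ and
identify it with the set of archimedean places. A CM extension of $F$ is given
the CM type induced from $\Phi$. We write the group
$$\CP=\C^\times/\Qb^\times$$
additively, and $[z]$ denotes the class of $z$. Note that $\CP$ is a
$\Q$-vector space.

By a \emph{representation of rank $n$ over $F$} we mean an isobaric sum $X$ on
$\GL_n(\A_F)$ of unitary cuspidal representations such that, for $v\in\Phi$, the
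parameter of $X_v$ is $\bigoplus_{i=1}^n (z/\bar z)^{a_{v,i}}$, and the
\emph{exponents} $a_{v,i}$ are either all in $\Z$ or all in $\frac12+\Z$. The
family of exponents is the \emph{type} of $X$. We call $X$ \emph{regular} if
$a_{v,i}\ne a_{v,j}$ for $i\neq j$, and \emph{spaced} if
$$|a_{v,i}-a_{v,j}|\ge 8\qquad (v\in\Phi,\ i\ne j).$$
A regular cuspidal $X$ becomes cohomological after a twist by $|\det|^u$ with
$u\in\{0,\frac12\}$, so its finite part is defined over $\Qb$ \cite{clozel}.
A \emph{character} is a representation of rank one. As $F$ is CM, there are
characters of every type, and even conjugate self-dual ones
($\chi^c=\chi^{-1}$).

We use partial $L$-functions $L^S$, where $S$ is a sufficiently large finite set
of places. Let $L^S(s,V)$ be an Euler product of degree $D$ over $F$, obtained
from such representations by operations of linear algebra, with exponents
$x_{v,1},\dots,x_{v,D}$. Its \emph{critical points} are the numbers
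$m\equiv x_{v,k}\pmod\Z$ with $1-\mu\le m\le\mu$, where $\mu=\min|x_{v,k}|$.
If $m\ge1$ is critical and $L^S(m,V)\neq0,\infty$, we put
\begin{equation}\label{eq:ell}
\ell(m,V)=[L^S(m,V)]-dDm\,[\pi]\ \in\ \CP .
\end{equation}
In all our cases the Euler factors at $m$ are non-zero algebraic numbers, so $S$
plays no role. The quantity \eqref{eq:ell} is additive in $V$ and is unchanged by
induction from a CM extension. We write $\ell(V)$ when it does not depend on $m$.
Two known results are used throughout.

\smallskip
\noindent\textbf{(R)} \emph{Let $X,Y$ be regular, with exponents $a_{v,i}$,
$b_{v,j}$, and let $|a_{v,i}+b_{v,j}|\ge1$ for all $v,i,j$. Then
$L^S(m,X\times Y)\ne0,\infty$ for $m\ge1$, and $\ell(m,X\times Y)$ is the same
for all critical $m\ge1$.} The first assertion is due to Jacquet--Shalika and
Shahidi (see \cite{shahidi-book}). The second is the theorem of
Harder--Raghuram \cite{HR-note,HR-book} on ratios of successive critical values,
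in the version for totally imaginary fields proved by Raghuram \cite{raghuram}.

\smallskip
\noindent\textbf{(H)} \emph{For a character $\theta$ of a CM field $E$ and an
embedding $w:E\to\C$ there is a period $q_w(\theta)\in\CP$. It is additive in
$\theta$, hence zero if $\theta$ has finite order, and
$q_{w'}(\theta\circ N_{E'/E})=q_{w'|E}(\theta)$ for every embedding $E\to E'$ of
CM fields. If the exponents $b_w$ of $\theta$ satisfy $|b_w|\ge1$, then
$$\ell(\theta)=\sum_w\sgn(b_w)\,q_w(\theta),$$
where $w$ runs over the CM type.} This is Deligne's conjecture for Hecke
characters, proved by Blasius \cite{blasius}. The period $q_w(\theta)$ is the
motivic period recalled in Section~\ref{sec:product}.

\smallskip
A \emph{model} is a regular cuspidal representation $X_0=\AI_{E/F}(\theta)$,
automorphically induced \cite{AC} from a character $\theta$ of $E=FE^+$, where
$E^+/F^+$ is totally real and cyclic. Characters are models. Every regular type
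is the type of a conjugate self-dual model: take $[E:F]=n$, number the embeddings
above $v$ as $w_1,\dots,w_n$, and take $\theta$ conjugate self-dual with exponent
$a_{v,i}$ at $w_i$. For a model we put $q_{v,i}(X_0)=q_{w_i}(\theta)$.

\begin{lemma}\label{lem:model}
Let $X_0,Y_0$ be models with exponents $a_{v,i},b_{v,j}$. Then
\begin{align*}
\ell(X_0\times Y_0)&=\sum_v\sum_{i,j}\sgn(a_{v,i}+b_{v,j})
   \bigl(q_{v,i}(X_0)+q_{v,j}(Y_0)\bigr),\\
\ell(\Sym^2X_0)&=\sum_v\sum_{i\le j}\sgn(a_{v,i}+a_{v,j})
   \bigl(q_{v,i}(X_0)+q_{v,j}(X_0)\bigr),
\end{align*}
each formula being valid when its arguments of $\sgn$ have absolute value $\ge1$.
\end{lemma}

\begin{proof}
In both cases the parameter $V$ is a sum of representations induced from
characters of subfields of one CM Galois extension $L/F$. By (H), base change to
$L$ multiplies $\ell$ of such a character by the degree. Hence
$\ell(V)=\ell(V_L)/[L:F]$. Over $L$ the model $X_0$ is the sum of the conjugates
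of $\theta\circ N_{L/E}$. At an embedding above $v$, their exponents and periods
are the pairs $(a_{v,i},q_{v,i}(X_0))$. The same holds for $Y_0$. Now apply (H)
to the summands of $V_L$.
\end{proof}

\section{The case of $\GL_n$ and the definition of its periods}\label{sec:GLn}

Let $X$ be regular cuspidal of rank $n$. The relative Lie algebra cohomology of
its cohomological twist is one-dimensional in the lowest degree
$b_n=dn(n-1)/2$. We fix a generator once for each type, with the archimedean
component realized in its Whittaker model. This gives an isomorphism from the
Whittaker model of the finite part onto a Hecke summand of Betti cohomology. It
carries the $\Qb$-valued Whittaker functions onto a complex multiple of the
$\Qb$-rational classes. The class $p(X)\in\CP$ of this multiple is the
\emph{Betti--Whittaker period}. A further twist by an integral power of $|\det|$
amounts to cup product with a rational class of degree zero. With compatible
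generators it does not change $p(X)$.

The periods in our main result are finer. They are defined by the following
proposition, which is proved in Section~\ref{sec:eis}.

\begin{prop}\label{prop:RS}
One can attach to each spaced representation $X$ of rank $n$ elements
$q_{v,i}(X)\in\CP$ $(v\in\Phi,\ 1\le i\le n)$, agreeing with those above for
models, with the following property. If $X$ and $Y$ are spaced, with exponents
$a_{v,i}$ and $b_{v,j}$, and if $|a_{v,i}+b_{v,j}|\ge3$ for all $v,i,j$, then
\begin{equation}\label{eq:RS}
\ell(X\times Y)=\sum_{v\in\Phi}\sum_{i,j}\sgn(a_{v,i}+b_{v,j})
\bigl(q_{v,i}(X)+q_{v,j}(Y)\bigr).
\end{equation}
\end{prop}

Take for $Y$ a character $\chi$ with exponents $b_v$, and subtract the known
terms $q_v(\chi)$ from \eqref{eq:RS}. What remains is a step function of $(b_v)$,
which jumps by $2q_{v,i}(X)$ when $b_v$ crosses $-a_{v,i}$. So the $q_{v,i}(X)$
are determined by the twisted standard $L$-values of $X$, and conjugate self-dual
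twists suffice. We refer to this as \emph{uniqueness of the periods}. It gives
\begin{equation}\label{eq:twist}
q_{v,i}(X\otimes\chi)=q_{v,i}(X)+q_v(\chi).
\end{equation}

\begin{defn}
The \emph{standard periods} of $X$ are the numbers $\Omega_{v,i}(X)\in\C^\times$,
defined up to $\Qb^\times$ by $[\Omega_{v,i}(X)]=q_{v,i}(X)$. For a character we
write $\Omega_v(\chi)$.
\end{defn}

\begin{rem}
Proposition~\ref{prop:RS} is close to known results, and we claim no novelty for
its method. For conjugate self-dual representations that descend to unitary
groups, a sharper formula is due to Lin \cite{lin} and to
Grobner--Harris--Lin--Raghuram; see \cite[Theorem~1]{GHL}. It extends work of
Harris \cite{harris}, and its periods are Petersson norms of holomorphic forms.
Up to normalization, $\Omega_{v,i}(X)^2$ is then a quotient of two such norms.
The argument with $\GL_{N+1}\times\GL_N$ goes back to Mahnkopf \cite{mahnkopf}.
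Its use with non-tempered Eisenstein classes is due to Chen \cite{chen}, and the
removal of archimedean constants by comparison with induced representations is
found in \cite{lin,GL,chen}. We include a proof because we need the formula
without self-duality or descent hypotheses.
\end{rem}

\section{The case $G=\GL_{n_1}\times\dots\times\GL_{n_h}$}\label{sec:product}

Let $\sigma=\sigma_1\times\dots\times\sigma_h$, where $\sigma_i$ is a conjugate
self-dual cuspidal representation of rank $n_i$ over $F$ with integer exponents.
Integrality can always be reached by a twist.

\begin{defn}\label{def:gp}
We say that $\sigma$ is \emph{in general position} if
$|\sum_j c_j\,a_{v,j}(\sigma_i)|\ge18$ for all $i$, all $v$, and all non-zero
$(c_j)\in\{0,\pm1,\pm2\}^{n_i}$ with $\sum_jc_j=0$.
\end{defn}

Assume this. Let $\widehat G=\prod_i\GL_{n_i}(\C)$. For a weight
$\lambda=(\lambda_{i,j})$ of its diagonal torus put
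$$a_v(\lambda)=\sum_{i,j}\lambda_{i,j}\,a_{v,j}(\sigma_i),\qquad
\Omega_v(\lambda)=\prod_{i,j}\Omega_{v,j}(\sigma_i)^{\lambda_{i,j}} .$$
An algebraic representation of $\widehat G$ is \emph{elementary} if it has the
form $r_1\boxtimes\dots\boxtimes r_h$, where $r_i$ is a power of the determinant
times an exterior or symmetric power of the standard representation or of its
dual. These are exactly the irreducible representations whose weights have
multiplicity one \cite[Theorem~4.6.3]{howe}. We call such a representation
\emph{spaced for $\sigma$} if $|a_v(\lambda)-a_v(\lambda')|\ge8$ for all $v$ and
all pairs of distinct weights. This condition and Definition~\ref{def:gp} only
ask that the exponents avoid finitely many affine hyperplanes.

For a representation $r$ of $\widehat G$ and a character $\chi$ with exponents
$b_v$, we have the Langlands $L$-function $L^S(s,\sigma,r\otimes\chi)$. Its
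exponents are the numbers $a_v(\lambda)+b_v$, where $\lambda$ runs over the
weights of $r$.

Let us work out what Deligne's conjecture \cite{deligne} predicts. Let $M$ be a
motive over $F$ for absolute Hodge cycles, pure of weight $w$ and rank $D$, with
coefficients embedded in $\Qb$. Assume that $\det M$ is the motive of a Hecke
character. Write $L(s,M)=L(s-\frac w2,V)$, so that a Hodge type $(p,q)$ at $v$
corresponds to the exponent $x=(q-p)/2$. The space $H_v^{p,q}$ has two
$\Qb$-structures. One comes from $\mathrm{gr}^p$ of the de Rham realization at
$v$. The other comes, through the real Frobenius, from $\mathrm{gr}^q$ at
$\bar v$. Suppose that they have bases $e_k$ and $e_k'$ with
$e_k=z_{v,k}\,e'_k$, and put
$$q^{\rm mot}_{v,k}(M)=-\tfrac12[z_{v,k}].$$
Such bases exist if the Hodge numbers are at most one. They are inherited by
tensor constructions, under which the $q^{\rm mot}$ add as the exponents do. In
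rank one this defines the periods in (H).

A Betti volume element can be written as
$\delta_v\bigwedge e_k=\delta_{\bar v}\bigwedge e'_k$, so that
$\delta_{\bar v}=\delta_v\prod_kz_{v,k}$. The motive $\det M\otimes\det M^c$ is a
finite order twist of $\Q(-Dw)$, so $[\delta_v]+[\delta_{\bar v}]=-Dw[\pi]$. If
$M$ has a critical twist, the contribution of $v$ to Deligne's determinant is
$\delta_v\prod_{x_{v,k}<0}z_{v,k}$. Taking the Tate twist into account, Deligne's
conjecture modulo $\Qb^\times$ at a critical point $m\ge1$ therefore reads
\begin{equation}\label{eq:deligne}
\ell(m,V)=\sum_{v\in\Phi}\sum_{k=1}^D\sgn(x_{v,k})\,q^{\rm mot}_{v,k}(M).
\end{equation}
(Compare \cite{harris,lin}.) If the $\sigma_i$ correspond to motives, then
\eqref{eq:deligne} predicts that the critical values for every $r$ are explicit
monomials in the standard periods. This prediction no longer mentions motives,
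and it is what we prove.

\section{The main result on critical $L$-values}\label{sec:main}

\begin{thm}\label{thm:main}
Let $\sigma=\sigma_1\times\dots\times\sigma_h$ be as above and in general
position. Let $r=r'\otimes r''$, where $r'$ and $r''$ are elementary
representations of $\widehat G$, possibly trivial, that are spaced for $\sigma$.
Let $\chi$ be a character with exponents $b_v$ such that
$|a_v(\lambda)+b_v|\ge3$ for all $v$ and all weights $\lambda$ of $r$. Then
$L^S(s,\sigma,r\otimes\chi)$ is meromorphic on $\C$, and at every critical point
$m\ge1$ we have
\begin{equation}\label{eq:main}
L^S(m,\sigma,r\otimes\chi)\ \in\ \Qb^\times\cdot\pi^{\,dm\dim r}
\prod_{v\in\Phi}\ \prod_{\lambda}
\bigl(\Omega_v(\lambda)\,\Omega_v(\chi)\bigr)^{\sgn(a_v(\lambda)+b_v)},
\end{equation}
where $\lambda$ runs over the weights of $r$, with multiplicity.
\end{thm}

The theorem includes $\Lambda^k$ and $\Sym^k$ on $\GL_n$ for all $k$ and $n$, and
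the products $L(s,\sigma_1\times\dots\times\sigma_h)$ for all $h$ and all ranks.
Exterior powers are of particular interest. Up to a twist, $L(s,\sigma,\Lambda^k)$
is the factor attached to $\sigma$ in the zeta function of a unitary Shimura
variety which has signature $(k,n-k)$ at one place and is definite at the others
\cite{kottwitz}. General signatures lead to tensor products of exterior powers.

\begin{cor}\label{cor:irr}
Let $r$ be an irreducible representation of $\widehat G$ whose highest weight is
the sum of the highest weights of two elementary representations. If all
$n_i\le3$, then every irreducible $r$ has this property. There is a finite set of
affine hyperplanes, depending only on $r$, such that \eqref{eq:main} holds for all
critical $m\ge1$ whenever the exponents of $(\sigma,\chi)$ avoid these
hyperplanes at every $v$.
\end{cor}

\begin{cor}\label{cor:motive}
In the situation of Theorem~\ref{thm:main} or Corollary~\ref{cor:irr}, suppose
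that $\sigma_i$ has the $L$-function and the Hodge types of a motive $M_i$ as in
Section~\ref{sec:product}. If Deligne's conjecture holds modulo $\Qb^\times$ for
the twists of the $M_i$ by Hecke characters, then it holds modulo $\Qb^\times$ for
the twist of $r(M_1,\dots,M_h)$ by $\chi$, at every critical point $m\ge1$.
\end{cor}

The hypothesis of Corollary~\ref{cor:motive} is known when $F$ is imaginary
quadratic and the $\sigma_i$ are twists of base changes of elliptic newforms, of
any levels \cite{shimura,blasius-app}. For the motives in the cohomology of ball
quotients it is the subject of Grobner--Harris--Lin \cite{GHL}, where it is
obtained for conjugate self-dual twists under regularity and local hypotheses and
a conjecture on archimedean integrals.

\begin{rem}
The closest earlier results are the Rankin--Selberg formula quoted in
Section~\ref{sec:GLn} and the theorems of Chen \cite{chen} for $\GL_2/\Q$. Chen
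proves Deligne's conjecture for all symmetric powers of a newform of weight at
least $5$. He also proves it for tensor products of $h$ newforms with
sufficiently spread weights, where $h-2$ of the forms have level one if $h\ge5$.
Lin \cite{lin} studies the behaviour of periods under base change and automorphic
induction.

Potential automorphy and \eqref{eq:RS} alone express
$L(m,\sigma,\Lambda^k\otimes\chi)$ through $\binom nk$ unknown periods at each
place. The content of the theorem is that these are products of the $n$ periods
of $\sigma$. For $\GL_2$ such relations come from decomposing Rankin--Selberg
products. For $\GL_n$ that cannot suffice, because the $\Lambda^k$ are
algebraically independent in the representation ring. Our new step is to compute
the symmetric square $L$-value of the lift $\Lambda^k\sigma$ in two ways. One uses
Shalika periods over a totally real field. The other uses the quadratic identity
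\eqref{eq:graeffe}. Comparing them shows that the periods of the exterior powers
have vanishing second differences.
\end{rem}

\begin{rem}
The theorem falls short of the full conjecture in three respects. It is a
statement up to $\Qb^\times$, without Galois equivariance. It excludes infinity
types on finitely many hyperplanes. And it omits the centre $m=\frac12$, where
the $L$-function is not known to be holomorphic in general.
\end{rem}

\section{Eisenstein cohomology and proof of Proposition~\ref{prop:RS}}
\label{sec:eis}

Let $X_1,\dots,X_t$ be regular cuspidal representations of total rank $N$. Some
may have integer exponents and others half-integer exponents. Let $\Psi$ be
regular cuspidal of rank $N+1$, with exponents $\alpha_{v,i}$. We say that $\Psi$
\emph{interlaces} $(X_1,\dots,X_t)$ if, for each $v$, the negatives of the $N$
exponents of the $X_j$ lie one in each of the $N$ gaps between the
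$\alpha_{v,i}$, at distance at least $1$ from every $\alpha_{v,i}$. In that case
let $s_j$ be the element of $\{1,\frac32\}$ which is critical for
$\Psi\times X_j$.

\begin{lemma}\label{lem:eis}
Suppose that $\Psi$ interlaces $(X_1,\dots,X_t)$ and that $s_1\ge\dots\ge s_t$.
Then
$$\sum_j\ell(\Psi\times X_j)=p(\Psi)+\sum_jp(X_j)
+\sum_{i<j}\ell(X_i\times X_j^\vee)+C,$$
where $C\in\CP$ depends only on $F$ and on the types of $\Psi,X_1,\dots,X_t$.
\end{lemma}

\begin{proof}
Choose $u\in\{0,\frac12\}$ such that $\Psi'=\Psi\otimes|\det|^u$ is cohomological.
Put $u_j=s_j-\frac12-u$, and let
$$\tau=\bigotimes_jX_j\otimes|\det|^{u_j},\qquad \Sigma=\Ind_P^{\GL_N}\tau .$$
The induction is normalized, and $P$ is the standard parabolic subgroup with the
corresponding Levi factor $M_P$.

\emph{The archimedean places.} The representation $\Sigma_v$ is induced from the
characters $z^{a+u_j}\bar z^{-a+u_j}$, where $a$ is an exponent of $X_j$. Both
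powers lie in $\frac{N-1}2+\Z$. The numbers $a$ are at mutual distance at least
$2$, and $|u_i-u_j|\le\frac12$. Hence the powers of $z$ are distinct, and those of
$\bar z$ are in the opposite order. So $\Sigma_v$ is irreducible, generic and
cohomological, with one-dimensional cohomology in the lowest degree. Since
$|\alpha_{v,i}+a|\ge s_j$, adding $u+u_j=s_j-\frac12$ to $\pm(\alpha_{v,i}+a)$
does not change its sign. By the branching law, the tensor product of the
coefficient systems of $\Psi'$ and $\Sigma$ therefore has a non-zero
$\GL_N$-invariant linear form. For any such pair of generic cohomological
representations, tempered or not, Jin--Liu--Sun \cite[\S1.6]{JLS} prove that the
archimedean Rankin--Selberg integral at $s=\frac12$ induces a non-zero pairing of
the lowest degree cohomology groups. Its value $c_\infty\ne0$ on fixed generators
depends only on the types.

\emph{The Eisenstein class.} No two $X_j$ are twists of each other by a power of
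$|\det|$. So the completed $L$-functions of $X_i\times X_j^\vee$, for $i\ne j$,
are entire, and they do not vanish for $\mathrm{Re}(s)\ge1$. The normalized
intertwining operators are holomorphic on the closed positive chamber
\cite[I.10]{MW}. Hence the Eisenstein series $E(f)$ are holomorphic at $\tau$. By
\cite{MW}, no residual representation of a Levi subgroup has cuspidal support
$\tau$. Franke's filtration \cite[Theorem~14]{franke} of the space $\CA_\tau$ of
automorphic forms with this support therefore has one step: $\CA_\tau$ is spanned
by the Taylor coefficients at $\tau$ of these Eisenstein series.

In the constant term along $P$, only the identity Weyl element contributes to the
$\tau$-component. So the $\tau$-component of the constant term is an isomorphism
from $\CA_\tau$ onto the representation induced from the corresponding space for
$M_P$. By \cite[Theorem~18]{franke} and \cite{FS}, restriction to the $P$-face of
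the Borel--Serre boundary thus gives an isomorphism
$$H^{b_N}(S^{\GL_N},\E)_\tau\ \xrightarrow{\ \sim\ }\
{}^{\rm a}\Ind_{P(\A_{F,f})}^{\GL_N(\A_{F,f})}\,
H^{b_N-l(w)}(S^{M_P},\E_w)_\tau .$$
Here $S^{\GL_N}$ and $S^{M_P}$ are the locally symmetric spaces, $\E$ is the
coefficient system of $\Sigma$, $w$ is the Kostant representative determined by
$\tau_\infty$, and ${}^{\rm a}\Ind$ is unnormalized induction. The degree on the
right is the sum of the lowest degrees of the $X_j$. Both sides are Hecke
summands, and the map is defined over $\Qb$.

Choose the generator for $\Sigma_\infty$ which corresponds, by Delorme's lemma, to
the product of the generators for the $X_j$. Let the finite part of $f$ take its
values in the $\Qb$-valued Whittaker functions of $\tau_f$. By the isomorphism,
the class defined by $E(f)$ is then a $\Qb$-rational class times a complex number
of class $\sum_jp(X_j)$.

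\emph{The pairing.} A $\Qb$-valued Whittaker function of $\Psi'_f$ gives a
compactly supported class, which is a $\Qb$-rational class times a number of class
$p(\Psi)$. Pull it back to $\GL_N(F)\backslash\GL_N(\A_F)/K_\infty K_f$, with
$K_\infty$ maximal compact. This space has dimension $dN^2=b_{N+1}+b_N$, and its
map to $S^{\GL_{N+1}}$ is proper. Pair the result with the Eisenstein class. As
cusp forms decrease rapidly, the pairing is the global Rankin--Selberg integral at
$s=\frac12$. By the formula for the Whittaker coefficient of $E(f)$
\cite[Chapter~7]{shahidi-book}, it equals
$$c_\infty\cdot\prod_{v\in S,\ v\nmid\infty}Z_v\cdot
\frac{\prod_jL^S(s_j,\Psi\times X_j)}
{\prod_{i<j}L^S(1+s_i-s_j,X_i\times X_j^\vee)},$$
up to a constant coming from the measures. Here $Z_v$ is the local integral of a
Whittaker function $W_v$ of $\Psi'_v$ against the Jacquet integral of $f_v$. Take
$f_v$ supported in the open cell, with Jacquet integral at $1$ algebraic and
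non-zero. Then use the Kirillov model to choose $W_v$ with $W_v(1)=1$ whose
restriction to $\GL_N(F_v)$ is supported near $1$ modulo the upper unipotent
subgroup. This gives $Z_v\in\Qb^\times$. All the $L$-values are critical and
non-zero by (R). Taking classes in $\CP$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:RS}]
By additivity we may assume that $X$ and $Y$ are cuspidal. Choose a model $X_0$ of
the same type as $X$, with $X_0=X$ if $X$ is a model. Put
$$\Delta_X(Y)=\ell(X\times Y)-\ell(X_0\times Y).$$
We claim that there are $R_{v,i}(X)\in\CP$ such that, for all $Y$ as in the
proposition,
\begin{equation}\label{eq:Delta}
\Delta_X(Y)=\sum_v\sum_{i,j}\sgn(a_{v,i}+b_{v,j})\,R_{v,i}(X).
\end{equation}
For models this holds with $R_{v,i}=0$, so let $n\ge2$.

Call a list $\mathbf Y=(Y_1,\dots,Y_k)$ of regular cuspidal representations
\emph{admissible} if, at each $v$, the exponents of $X,Y_1^\vee,\dots,Y_k^\vee$
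are at mutual distance at least $3$. Put
$\Delta_X(\mathbf Y)=\sum_j\Delta_X(Y_j)$. There is a model $\Psi$ which
interlaces $(X,Y_1^\vee,\dots,Y_k^\vee)$ and for which $\Psi\times X$ has
exponents in $\frac12+\Z$. The last condition allows us to put $X$ first in
Lemma~\ref{lem:eis}. Apply the lemma with $X$ and with $X_0$, and subtract:
\begin{equation}\label{eq:key}
\Delta_X(\mathbf Y)=\Delta_X(\Psi)-p(X)+p(X_0).
\end{equation}
So two admissible lists have the same $\Delta_X$ if one $\Psi$ serves for both.
This has two consequences.

(a) $\Delta_X(\mathbf Y)$ depends only on the sets of exponents of $\mathbf Y$ at
the places $v$, and not on how they are distributed among the $Y_j$.

(b) For an admissible character $\chi$ with exponents $b_v$, the value
$\Delta_X(\chi)$ depends only on the vector $g=(g_v)$, where
$g_v=\#\{i:a_{v,i}+b_v<0\}$. Indeed, one can choose the two numbers
$-\alpha_{v,i}$ adjacent to $-b_v$ at distance $\frac32$ from the neighbouring
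exponents of $X$, and very far away on a side which has no such exponent. We write
$\Delta_X(\chi)=\varphi(g)$. As $X$ is spaced, every $g\in\{0,\dots,n\}^\Phi$
occurs.

Let $\chi$ have position $g$, and let $\chi'$ have very large exponents in the
same class modulo $\Z$. Exchange the exponents of $\chi$ and $\chi'$ at one place
$v$. By (a),
$$\varphi(g)+\varphi(0)=\varphi(g-g_v\mathbf e_v)+\varphi(g_v\mathbf e_v),$$
where $\mathbf e_v$ is the unit vector at $v$. So $\varphi$ is a sum of functions
of the separate $g_v$. We can therefore write
$$\Delta_X(\chi)=\kappa+\sum_{v,i}\sgn(a_{v,i}+b_v)R_{v,i}(X)$$
with $\kappa,R_{v,i}(X)\in\CP$. By (a), an admissible $Y$ can be replaced by a
list of characters. So \eqref{eq:Delta} follows once we know that $\kappa=0$.

The numbers $-a_{v,i}$ cut the real line into $n+1$ intervals. Let $Y^+$ be an
admissible model of rank $n+1$ with one exponent in each interval. Let $Y^-$ be
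one of rank $n-1$ with one exponent in each bounded interval. Then $Y^+$
interlaces $X$, and $X$ interlaces $Y^-$. The same is true with $X_0$ in place of
$X$. Lemma~\ref{lem:eis} with $t=1$ gives
$$\Delta_X(Y^+)=p(X)-p(X_0)=\Delta_X(Y^-).$$
By (a), the difference of the outer terms is
$\varphi(0,\dots,0)+\varphi(n,\dots,n)=2\kappa$. Hence $\kappa=0$, and
\eqref{eq:Delta} is proved.

Put $q_{v,i}(X)=q_{v,i}(X_0)+R_{v,i}(X)$. Since
$$\ell(X\times Y)=\Delta_X(Y)+\Delta_Y(X_0)+\ell(X_0\times Y_0),$$
formula \eqref{eq:RS} follows from \eqref{eq:Delta} and Lemma~\ref{lem:model}.
\end{proof}

\section{Shalika periods and the symmetric square}\label{sec:sym}

\begin{prop}\label{prop:sym}
Let $X$ be spaced, with integer exponents $a_{v,i}$ and with conjugate self-dual
cuspidal summands. There is $C(X)\in\CP$ with the following property. Let $\chi$
be a conjugate self-dual character with exponents $b_v\in\frac12+\Z$, such that
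$|a_{v,i}+a_{v,j}+2b_v|\ge8$ for all $v,i,j$. Then
\begin{multline*}
\ell\bigl(1,\Sym^2(X\otimes\chi)\bigr)=C(X)\\
+\sum_v\sum_{i\le j}\sgn(a_{v,i}+a_{v,j}+2b_v)
\bigl(q_{v,i}(X)+q_{v,j}(X)+2q_v(\chi)\bigr).
\end{multline*}
\end{prop}

The comparison of periods in the proof is modelled on the one used for Asai
$L$-values by Grobner--Harris--Lapid \cite{GHLapid}.

\begin{proof}
The cross terms in the symmetric square of a sum are covered by \eqref{eq:RS} and
\eqref{eq:twist}, and rank one is covered by (H). So let $X$ be cuspidal of rank
$n\ge2$. Let $X_0$ be a conjugate self-dual model of the same type. Put
$$Z=X\otimes\chi,\qquad z_{v,i}=a_{v,i}+b_v,\qquad
R_{v,i}=q_{v,i}(X)-q_{v,i}(X_0).$$
For an element of $\CP$ built from $X$, the symbol $\partial$ denotes its value
for $X$ minus its value for $X_0$.

At each $v$ the $2n$ half-integers $\pm z_{v,i}$ are at mutual distance at least
$8$. In particular $L^S(s,Z\times Z)$ is finite at $s=1$. Neither its symmetric
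square factor nor its exterior square factor vanishes there \cite{shahidi-97}.
Hence $L^S(1,\Sym^2Z)\ne0,\infty$.

Let $\Pi=\AI_{F/F^+}(Z)$. It is a self-dual, cohomological, cuspidal
representation of $\GL_{2n}(\A_{F^+})$, and $\Pi_\infty$ does not change when $X$
is replaced by $X_0$. Such a representation is of symplectic type
\cite[Proposition~1.1]{CK}. So its central character is trivial,
$L^S(s,\Lambda^2\Pi)$ has a simple pole at $s=1$, and $\Pi$ has a non-zero
Shalika period \cite{JS}.

We use the locally symmetric space of $\mathrm{PGL}_{2n}/F^+$. For each signature
$\epsilon\in\{\pm\}^d$, the $\epsilon$-part of the cohomology of $\Pi_\infty$ is
one-dimensional in the lowest degree $dn^2$ and in the highest degree
$d(n^2+n-1)$. As in Section~\ref{sec:GLn}, the Whittaker model gives periods
$p_b^\epsilon$ and $p_t^\epsilon$ in these two degrees. The Shalika model gives in
the same way a period $\omega^\epsilon$ in the highest degree \cite{GR}. All
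archimedean choices are made in the same way for $X$ and $X_0$. Fix two signatures
$\epsilon,\epsilon'$ that are paired by Poincar\'e duality. We establish four
relations.

\smallskip
(i) Poincar\'e duality between the two degrees is perfect and defined over $\Qb$.
It is computed by the Petersson product. In terms of Whittaker functions, this is
$\Res_{s=1}L^S(s,\Pi\times\Pi)$ times local pairings. At the finite places these
are algebraic and non-zero for suitable compactly supported Kirillov functions.
Thus, as in Balasubramanyam--Raghuram \cite{BR},
$$\partial[\Res_{s=1}L^S(s,\Pi\times\Pi)]
=\partial p_b^\epsilon+\partial p_t^{\epsilon'}.$$

(ii) Take the residue at $s=1$ of the Jacquet--Shalika integral \cite{JS}. We use
a fixed Schwartz function $\phi=\otimes\phi_v$ with $\hat\phi(0)\neq0$, whose
finite components are characteristic functions of lattices. This shows that the
Shalika period of the cusp form with Whittaker function $\otimes W_v$ is a
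constant times
$$\Res_{s=1}L^S(s,\Lambda^2\Pi)\cdot\prod_{v\in S}J_v(1,W_v,\phi_v),$$
where the local integrals converge at $s=1$. Let $v$ be finite and let $W_v$ be
$\Qb$-valued. Then $J_v(s,W_v,\phi_v)$ is a rational function of
$(\mathrm Nv)^{-s}$ whose Laurent coefficients are algebraic, so its value at $1$
is algebraic. The archimedean factor is a non-zero Shalika functional which
depends only on $\Pi_\infty$. So the $\Qb$-structures given by the two models
differ by the residue and by a constant depending only on $\Pi_\infty$. Hence
$$\partial p_t^{\epsilon'}
=\partial[\Res_{s=1}L^S(s,\Lambda^2\Pi)]+\partial\omega^{\epsilon'}.$$

(iii) Let $\xi'$ be a finite order character of $F^+$ of suitable signature. By
Grobner--Raghuram \cite[Theorem~7.1.2]{GR} and Sun's non-vanishing theorem
\cite{sun}, the class of the critical value $L^S(\frac32,\Pi\otimes\xi')$ is
$\omega^{\epsilon'}$ plus a constant depending only on $\Pi_\infty$. This value is
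a value of the standard $L$-function of a finite order twist of $Z$. So
\eqref{eq:RS} gives
$$\partial\omega^{\epsilon'}=\sum_{v,i}\sgn(z_{v,i})R_{v,i}.$$

(iv) Choose characters $\chi_1,\dots,\chi_{n-1}$ of $F$ with integer exponents.
We take the exponent $y_{v,j}$ of $\chi_j$ in the $j$-th gap between the numbers
$|z_{v,i}|$, at distance at least $3$ from them. For a finite order character
$\xi$ of $F^+$ put
$$\Sigma=\xi\otimes\bigl(1\boxplus\AI_{F/F^+}(\chi_1)\boxplus\dots\boxplus
\AI_{F/F^+}(\chi_{n-1})\bigr).$$
This is a cohomological sum of unitary cuspidal representations on
$\GL_{2n-1}/F^+$. Its exponents $0,\pm y_{v,j}$ interlace those of $\Pi$, and the
branching condition holds at the critical point $\frac32$. By Li--Liu--Sun
\cite[Theorem~1.2]{LLS}, the class of $L^S(\frac32,\Pi\times\Sigma)$ is then a
lowest degree period of $\Pi$, plus a constant depending only on $\Sigma$ and
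$\Pi_\infty$. As $2n-1$ is odd, we can choose $\xi$ so that the period is
$p_b^\epsilon$. Now $L^S(s,\Pi\times\Sigma)$ is the product of the $L$-functions
of the twists of $Z\otimes(\xi\circ N_{F/F^+})$ by $1$, the $\chi_j$ and the
$\chi_j^c$. Put $k_{v,i}=\#\{j:|z_{v,j}|\le|z_{v,i}|\}$. Exactly $2k_{v,i}-1$ of
the numbers $0,\pm y_{v,j}$ have absolute value less than $|z_{v,i}|$. The
contributions of the others to \eqref{eq:RS} cancel in pairs. Hence
$$\partial p_b^\epsilon=\sum_{v,i}(2k_{v,i}-1)\sgn(z_{v,i})R_{v,i}.$$

\smallskip
Together, (i)--(iv) give
\begin{align*}
\partial[L^S(1,\Sym^2\Pi)]&=\sum_{v,i}2k_{v,i}\sgn(z_{v,i})R_{v,i}\\
&=\sum_v\sum_{i\le j}\sgn(z_{v,i}+z_{v,j})(R_{v,i}+R_{v,j})
+\sum_v\sum_{i\ne j}\sgn(a_{v,i}-a_{v,j})R_{v,i}.
\end{align*}
For the second equality, note that $\sgn(z+z')+\sgn(z-z')$ equals $2\sgn(z)$ if
$|z'|<|z|$, and equals $0$ if $|z'|>|z|$. The last double sum does not depend on
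$\chi$. Moreover
$$L^S(s,\Sym^2\Pi)=L^S(s,\Sym^2Z)\,L^S(s,\As^+Z).$$
The Asai factor depends on $\chi$ only through its restriction to
$\A_{F^+}^\times$. For all our $\chi$ this restriction is the quadratic character
of $F/F^+$. Therefore
$$\partial\,\ell(1,\Sym^2Z)=C(X)+
\sum_v\sum_{i\le j}\sgn(z_{v,i}+z_{v,j})(R_{v,i}+R_{v,j}),$$
with $C(X)$ independent of $\chi$. Adding the formula of Lemma~\ref{lem:model} for
the model $X_0\otimes\chi$ finishes the proof.
\end{proof}

\section{Potential automorphy and proof of Theorem~\ref{thm:main}}
\label{sec:proof}

\subsection*{Passing to a larger field}
Let $\mathcal R$ be the finite set of representations of $\widehat G$ consisting
of:
\begin{itemize}
\item all exterior powers of the standard representations, and their duals;
\item the powers $\Sym^j$, $j\le k$, of the $i$-th standard representation and
their duals, whenever $\Sym^k$ or its dual occurs in the $i$-th factor of $r'$ or
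$r''$;
\item the factors of $r'$ and $r''$, and the partial products of the factors of
each.
\end{itemize}
By our hypotheses, every member of $\mathcal R$ is spaced for $\sigma$.

Each $\sigma_i$ has a compatible system $\rho_i$ of Galois representations with
the same $L$-function. It is regular and pure of weight $0$, and the isomorphism
$\rho_i^c\simeq\rho_i^\vee$ is given by a symmetric pairing; see
\cite[Theorem~2.1.1]{BLGGT}, \cite{BC} and \cite[\S1]{PT}. A symmetric pairing
induces symmetric pairings on duals, tensor products, and exterior and symmetric
powers. So for each $\varrho\in\mathcal R$ the system
$\varrho(\rho_1,\dots,\rho_h)$ is pure, regular, polarized and totally odd.

Patrikis--Taylor \cite[Theorem~2.1]{PT} prove the following for any finite set of
such systems, with no irreducibility hypothesis. There is a CM Galois extension
$F'/F$ such that each of them is a direct sum of polarized systems over $F$ that
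become cuspidal automorphic over $F'$. Each summand is irreducible over $F'$ at
some prime \cite[Theorem~1.7]{PT}. By solvable descent
\cite[Lemma~2.2.2]{BLGGT}, it is then automorphic over every intermediate field
$K$ with $F'/K$ solvable. Over such a field $K$, each $\varrho\in\mathcal R$ thus
gives a spaced representation $\varrho(\sigma)_K$. Its exponents are the
$a_v(\lambda)$, and its cuspidal summands are conjugate self-dual.

\subsection*{The period relations over $F'$}
In this step we work over $F'$, and $v$ runs over its CM type. Let $q_v(\lambda)$
be the linear function of $\lambda$ formed from the periods of the
$(\sigma_i)_{F'}$. Call $\varrho\in\mathcal R$ \emph{good} if, for every weight
$\lambda$ of $\varrho$ and every $v$, the period of $\varrho(\sigma)_{F'}$ at the
exponent $a_v(\lambda)$ equals $q_v(\lambda)$.

If $\varrho'$ and $\varrho''$ are good, then \eqref{eq:RS} and \eqref{eq:twist}
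give \eqref{eq:main} over $F'$ for $\varrho'\otimes\varrho''$. Conversely, if
\eqref{eq:main} holds over $F'$ for $\varrho\in\mathcal R$ and all permitted
$\chi$, then $\varrho$ is good, by uniqueness of the periods. We show that every
member of $\mathcal R$ is good.

\smallskip
\emph{Exterior powers.} Fix one factor $\GL_n$ of $G$, and let $X_k$ be the
representation over $F'$ attached to $\Lambda^k$. Its exponents are indexed by the
$k$-element subsets $I$ of $\{1,\dots,n\}$. Let $q_{v,I}$ be the corresponding
period, so that $q_{v,\emptyset}=0$. We must show that
$q_{v,I}=\sum_{i\in I}q_{v,\{i\}}$.

Let $e_k$ be the $k$-th elementary symmetric polynomial. The identity
$\prod(1-x_it)\prod(1+x_it)=\prod(1-x_i^2t^2)$ gives
$e_k(x^2)=\sum_{j\in\Z}(-1)^je_{k-j}(x)e_{k+j}(x)$. The character of
$\Sym^2(\Lambda^k)$ is $\frac12(e_k(x)^2+e_k(x^2))$. So in the representation
ring of $\GL_n$ we have
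\begin{equation}\label{eq:graeffe}
\Sym^2(\Lambda^k)=\sum_{j\ge0}(-1)^j\,\Lambda^{k-j}\otimes\Lambda^{k+j}.
\end{equation}

Let $1\le k\le n-1$. All weights in \eqref{eq:graeffe} lie in the set $\mathcal N$
of vectors $\nu\in\{0,1,2\}^n$ with sum $2k$. Let $\chi$ be conjugate self-dual,
with exponents $b_v\in\frac12+\Z$ such that
\begin{equation}\label{eq:far}
|a_v(\nu)+2b_v|\ge8\qquad\text{for all $v$ and all }\nu\in\mathcal N .
\end{equation}
Twisted by $\chi^2$, \eqref{eq:graeffe} is an identity of Euler products. At $s=1$
it gives
$$\ell\bigl(1,\Sym^2(X_k\otimes\chi)\bigr)
=\sum_{j\ge0}(-1)^j\,\ell\bigl(X_{k-j}\times(X_{k+j}\otimes\chi^2)\bigr).$$
Evaluate the left side by Proposition~\ref{prop:sym} and the right side by
Proposition~\ref{prop:RS}. The terms $q_v(\chi)$ cancel, because the two sides of
\eqref{eq:graeffe} have the same weights. We obtain
\begin{equation}\label{eq:step}
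\sum_v\sum_{\nu\in\mathcal N}\sgn\bigl(a_v(\nu)+2b_v\bigr)\,D_{v,\nu}=C(X_k),
\end{equation}
where
$$D_{v,\nu}=\sum_{j\ge0}(-1)^j
\sum_{\substack{(I,J):\ 1_I+1_J=\nu\\ |I|=k-j}}(q_{v,I}+q_{v,J})
\ -\sum_{\substack{\{I,J\}:\ 1_I+1_J=\nu\\ |I|=|J|=k}}(q_{v,I}+q_{v,J}).$$
The first inner sum is over ordered pairs. The last sum is over unordered pairs,
with $I=J$ allowed. Neither $D_{v,\nu}$ nor $C(X_k)$ depends on $\chi$.

By general position, the integers $a_v(\nu)$, $\nu\in\mathcal N$, are at mutual
distance at least $18$. So each interval between them contains an odd integer
$-2b_v$ that satisfies \eqref{eq:far}. Move one $-2b_v$ across one $a_v(\nu)$,
keeping the other places fixed. Then \eqref{eq:step} gives $D_{v,\nu}=0$.

Now let $B$ be a set of $k-1$ indices, let $x,y$ be distinct indices outside $B$,
and take $\nu=2\cdot1_B+1_{\{x,y\}}$. The pair $\{B\cup\{x\},B\cup\{y\}\}$ occurs
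twice in the term $j=0$ and once in the last sum. The pair $(B,B\cup\{x,y\})$
occurs in the term $j=1$. There are no other terms. So $D_{v,\nu}=0$ says that
$$q_{v,B\cup\{x,y\}}=q_{v,B\cup\{x\}}+q_{v,B\cup\{y\}}-q_{v,B}.$$
By induction on $|I|$ we get $q_{v,I}=\sum_{i\in I}q_{v,\{i\}}$. Thus all exterior
powers are good. In particular the determinant is good. By \eqref{eq:twist},
twisting by its powers preserves goodness.

\smallskip
\emph{Symmetric powers.} We have
$\Sym^k=\sum_{j\ge1}(-1)^{j-1}\Lambda^j\otimes\Sym^{k-j}$, and every weight on the
right is a weight of $\Sym^k$. By induction on $k$, formula \eqref{eq:main} holds
for each term on the right. So it holds for $\Sym^k$, which is therefore good.

\smallskip
\emph{Duals.} If $X$ and $\chi$ are conjugate self-dual, then
$$L^S(s,X^\vee\otimes\chi^{-1})=L^S(s,X^c\otimes\chi^c)=L^S(s,X\otimes\chi)$$
for $S$ stable under $c$. By uniqueness, the period of $X^\vee$ at the exponent
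$-a_{v,i}$ is $-q_{v,i}(X)$. So duals of good representations are good.

\smallskip
\emph{Products.} If $\varrho'$ and $\varrho''$ are good and
$\varrho'\otimes\varrho''\in\mathcal R$, then \eqref{eq:main} holds for this
product, so it is good. By induction on the number of factors, $r'$ and $r''$ are
good. This proves \eqref{eq:main} over $F'$ for $r=r'\otimes r''$.

\subsection*{Descent to $F$}
Let $V$ stand for the Euler product of $(\sigma,r\otimes\chi)$, and let $V_K$ be
its base change to $K$. If $F'/K$ is solvable, then $V_K$ is a Rankin--Selberg
product to which (R) and \eqref{eq:RS} apply. Hence $\ell(m,V_K\otimes\xi)$
depends neither on the critical point $m\ge1$ nor on the finite order character
$\xi$. For a cyclic extension $K'/K$ inside $F'$ it follows that
$\ell(V_{K'})=[K':K]\,\ell(V_K)$. Going up a tower of cyclic extensions, we get
$$\ell(V_K)=\ell(V_{F'})/[F':K].$$

By Brauer's theorem, the trivial character of $\Gal(F'/F)$ is a sum
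$\sum_jc_j\Ind_{K_j}^F\xi_j$, with $c_j\in\Z$, with $F'/K_j$ solvable, and with
$\xi_j$ of degree one. Thus
$$L^S(s,V)=\prod_jL^S(s,V_{K_j}\otimes\xi_j)^{c_j}.$$
This function is meromorphic, and it is finite and non-zero at $m$. Since
$\sum_jc_j[K_j:F]=1$, we obtain
$$\ell(m,V)=\sum_jc_j\,\ell(V_{K_j})=\ell(V_{F'})/[F':F].$$
By the result over $F'$ and by (H), this is \eqref{eq:main} over $F$, except that
$q_{v,j}(\sigma_i)$ is replaced by the average of the $q_{v',j}((\sigma_i)_{F'})$
over the places $v'$ above $v$. The same argument applies to the standard
representation of the $i$-th factor. By uniqueness of the periods, the average is
therefore $q_{v,j}(\sigma_i)$. This proves Theorem~\ref{thm:main}. \qed

\subsection*{Proof of the corollaries}
For Corollary~\ref{cor:irr}, consider one factor of $r$. Up to duality and a power
of the determinant, it is elementary or is one of
\begin{gather*}
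\Lambda^a\otimes\Lambda^b-\Lambda^{a+1}\otimes\Lambda^{b-1}\quad(a\ge b),\qquad
\sum_{j\ge0}(-1)^j\,\Sym^{a-j}\otimes\Lambda^{b+j},\\
\Sym^a\otimes(\Sym^b)^\vee-\Sym^{a-1}\otimes(\Sym^{b-1})^\vee,
\end{gather*}
with $a,b\ge1$. In each expression, every weight of every term is a weight of the
irreducible representation. So $r$ is an integral combination of products
$r'\otimes r''$ of elementary representations, all of whose weights are weights of
$r$. A critical point for $r\otimes\chi$ is then critical for each term. Outside
finitely many hyperplanes the theorem applies to each term, and both sides of
\eqref{eq:main} are multiplicative in $r$. For $n_i\le3$, a dominant weight is a
multiple of the determinant plus multiples of at most two fundamental weights.
These multiples are the highest weights of $\Sym^a$ and $(\Sym^b)^\vee$, which
gives the assertion about $n_i\le3$.

For Corollary~\ref{cor:motive}, compare \eqref{eq:deligne} for the twists of $M_i$
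with \eqref{eq:RS}. By uniqueness, $q^{\rm mot}_{v,j}(M_i)=q_{v,j}(\sigma_i)$. The
motivic periods add under tensor constructions. So \eqref{eq:main} is exactly
\eqref{eq:deligne} for the twist of $r(M_1,\dots,M_h)$ by $\chi$. \qed

\end{document}
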